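\documentclass[reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\E{\mathcal{E}}
\def\dv{\operatorname{div}}

\begin{document}

\title[Sharp localization for the Euler--Maxwell system]{The sharp localization threshold for the Euler--Maxwell two-fluid system in 3D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how fast a perturbation must decay at spatial infinity for the constant neutral state of the two-fluid Euler--Maxwell system to be stable in three dimensions. Smooth irrotational perturbations that are small with the weight $\la x\ra^\sigma$, $\sigma>1/2$, produce global solutions that stay small and scatter. For $\sigma=1/2$, arbitrarily small perturbations can reach arbitrarily large Sobolev norms. Both statements hold for all mass and temperature ratios for which the two sound speeds are distinct and below the speed of light. When $\sigma<2/3$ the decay of linear waves need not be integrable in time, and we close the energy estimates with bounds on energy fluxes.
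\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Statement of the main results}

In the two-fluid description of a plasma, the electrons and the ions are compressible fluids coupled through the electromagnetic field they generate. We study perturbations of a constant neutral state, with the pressure laws and the normalization of Guo, Ionescu, and Pausader \cite{GIP}. The densities $1+n$, $1+\rho$, the velocities $v,u$, and the fields $E,B$ solve, in $\R^3$,
\begin{equation}\label{EM}
\begin{aligned}
&\partial_tn+\dv((1+n)v)=0,&&\ve(\partial_tv+v\cdot\nabla v)+T\nabla n+E+v\times B=0,\\
&\partial_t\rho+\dv((1+\rho)u)=0,&&\partial_tu+u\cdot\nabla u+\nabla\rho-E-u\times B=0,\\
&\partial_tB+\nabla\times E=0,&&\partial_tE-(C_b/\ve)\nabla\times B=(1+n)v-(1+\rho)u.
\end{aligned}
\end{equation}
We impose the Gauss law and generalized irrotationality, both of which are preserved by the flow:
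\begin{equation}\label{con}
\dv E=\rho-n,\qquad B=\ve\nabla\times v=-\nabla\times u.
\end{equation}
Here $\ve>0$ is the mass ratio, $T>0$ is the temperature ratio, and $c_b:=\sqrt{C_b/\ve}$ is the speed of light. Let $c_i$ be the smaller and $c_e$ the larger of the sound speeds $1$ and $\sqrt{T/\ve}$. Our only assumption on the parameters is $c_i<c_e<c_b$, that is,
\begin{equation}\label{par}
T\neq\ve,\qquad C_b>\max(T,\ve).
\end{equation}
We collect the unknowns in the vector $U:=(\sqrt T\,n,\sqrt\ve\,v,\rho,u,E,c_bB)$.

The main theorem of \cite{GIP} gives global solutions when $\ve\leq10^{-3}$, $1\leq T\leq100$, and $C_b\geq6T$. The data must be small in $H^{10^4}$ and in an atomic space that corresponds roughly to the weight $\la x\ra^{1.01}$. We show that the exact threshold for the weight is $\la x\ra^{1/2}$.

\begin{theorem}\label{Main}
Assume \eqref{par}, and let $\sigma>1/2$ and $N\geq200$. There is $\overline\delta>0$ with the following property. If $U^0$ satisfies \eqref{con} and
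\begin{equation}\label{data}
\|U^0\|_{H^N}+\|\la x\ra^\sigma U^0\|_{H^{12}}=\delta\leq\overline\delta,
\end{equation}
then \eqref{EM}--\eqref{con} has a unique global solution $U\in C([0,\infty):H^N)$ with $U(0)=U^0$, and
\begin{equation}\label{concl}
\|U(t)\|_{H^N}+(1+t)^{1/2}\|U(t)\|_{W^{4,\infty}}\lesssim\delta,\qquad t\geq0.
\end{equation}
Moreover, $U(t)$ approaches a solution of the linearized system in $H^{N-1}$ as $t\to\infty$.
\end{theorem}

\begin{theorem}\label{Inst}
Assume \eqref{par}, and let $N\geq4$ and $\delta>0$. There are $t_1>0$ and a smooth solution $U$ of \eqref{EM}--\eqref{con} on $[0,t_1]$, with Schwartz initial data, such that
\[
\|\la x\ra^{1/2}U(0)\|_{H^N}\leq\delta,\qquad\|U(t_1)\|_{H^N}\geq1/\delta.
\]
\end{theorem}

Thus \eqref{data} implies \eqref{concl} if and only if $\sigma>1/2$.

\begin{remark}
\begin{itemize}
\item By interpolation, the data of \cite{GIP} satisfy \eqref{data} with $\sigma=3/5$. For those data \cite{GIP} gives faster decay than \eqref{concl}.
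\item The condition $T\neq\ve$ is necessary. If $T=\ve$, every irrotational compressible Euler flow gives a solution with $n=\rho$, $v=u$, $E=B=0$. Such flows can break down from arbitrarily small, smooth, compactly supported data \cite{Si}.
\item The proof allows the weight $\la x\ra^{1/2}\log^\gamma(2+|x|)$ in \eqref{data}, for a large constant $\gamma$. We do not find the best $\gamma$ or the best regularity. Theorem \ref{Inst} does not assert breakdown in finite time.
\end{itemize}
\end{remark}

\subsection{Earlier work}

\subsubsection{Single-fluid models}
The result of Sideris \cite{Si} shows that a neutral gas is unstable. Guo \cite{Gu} found that the electric field prevents this breakdown in the Euler--Poisson system for electrons, using the normal forms of Shatah \cite{Sh}. Guo and Pausader \cite{GP} treated the ions, whose dispersion relation degenerates at the origin and on a sphere. Cold ions were treated recently by Ertzbischoff, Jurja, and Widmayer \cite{EJW}, with a weight of order larger than $1$.

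\subsubsection{Models with several speeds}
Different speeds produce spheres of space-time resonances in the sense of \cite{GMS}. The Euler--Maxwell system for electrons was solved by Germain and Masmoudi \cite{GM}, who already had to deal with non-integrable decay, and by Ionescu and Pausader \cite{IP}; see also \cite{De,DIP}. For two fluids the closest result to ours is the theorem of \cite{GIP}. It was extended to related models in \cite{GIP2}. Lifespans in the presence of vorticity were estimated by Ionescu and Lie \cite{IL} for one fluid and by Sun \cite{Su} for two.

\subsubsection{Weakly localized data}
Data with little or no spatial decay have been treated for nonresonant Klein--Gordon equations and for cubic wave equations; see \cite{DF,Sc,GLY} and the references there. These results do not apply to \eqref{EM}, whose quadratic terms are resonant.

\subsection{Description of the method}

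As in \cite{IP,GIP}, we combine a high order energy estimate with a weighted estimate on the profiles, and we decompose the profiles in both space and frequency.

\subsubsection{Choice of the norms}
We use a single weighted $L^2$ norm, with weight $\la x\ra^{1/2}\log^\gamma(2+|x|)$. Estimates at a fixed time are too weak at this level of localization. We therefore also measure the quadratic variation of the profiles in time, as in \cite{HHK}, which lets us use space-time estimates for free waves.

\subsubsection{Analysis of the bilinear operators}
Kenig, Ponce, and Vega \cite{KPV} estimate products by pairing a local smoothing estimate with a maximal function estimate; see also \cite{IK}. We do this on the hyperplanes $x\cdot\omega=\zeta t$ through the space-time origin. A wave that starts at distance $R$ from such a hyperplane and reaches it at time $t$ has relative speed $R/t$. This gains exactly the weight $|x|^{1/2}$, whatever the resonant set is. The maximal function estimate deteriorates on the sphere $|\xi|=r_*$, where the ion dispersion relation has an inflection point. There we use an orthogonality argument.

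\subsubsection{The energy estimate}
Consider an ion wave of unit $L^2$ norm whose frequencies fill a box of size $S^{-1/3}\times S^{-1/2}\times S^{-1/2}$ centered at $r_*e_1$. Its weighted norm is about $S^{\sigma/2}$, and it keeps the amplitude $S^{-2/3}$ for a time $S$. So the usual $L^1_tW^{1,\infty}$ bound fails for $\sigma<2/3$, even for the linear flow. However, these waves are slower than all waves of high frequency. We exploit this through energy fluxes, in the spirit of Alinhac's ghost weight \cite{Al}.

\subsubsection{The instability}
We focus a small ion wave along a ray of the faster sound, where it compresses a high frequency wave packet. This is an acoustic analogue of photon acceleration \cite{Wi}. The effect is unbounded because $\int^\infty dt/t$ diverges.

\subsubsection{Organization of the paper}
Section \ref{sys} derives the dispersive system and Section \ref{ener} proves the energy estimate. Section \ref{defs} reduces Theorem \ref{Main} to a bootstrap proposition, which is proved in Sections \ref{part1} and \ref{part2}. Section \ref{inst} proves Theorem \ref{Inst}. Appendix \ref{appA} contains the linear estimates and Appendix \ref{appB} describes the resonances. Throughout, $N$ is an integer, and implicit constants may depend on $\ve,T,C_b,\sigma,N$.

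\section{The dispersive system and the local existence theory}\label{sys}

The system \eqref{EM} has the form
\begin{equation}\label{ql}
\partial_tU+iA(D)U+\sum_jM^j(U)\partial_jU=Q(U,U),\qquad A(\xi)=A_0+A_1(\xi),
\end{equation}
where the $M^j$ are linear, $Q$ is bilinear, and $A_0$ is a constant Hermitian matrix. The matrix $A_1(\xi)$ is real, symmetric, linear in $\xi$, and block diagonal, with an electron block, an ion block, and a Maxwell block. Its nonzero eigenvalues are $\pm c_i,\pm c_e,\pm c_b$. Under \eqref{con} we can also write $\partial_tU+iA(D)U=\mathcal N(U)$, where
\[
\mathcal N(U):=\big(-\sqrt T\dv(nv),\,-\sqrt\ve\,\nabla|v|^2/2,\,-\dv(\rho u),\,-\nabla|u|^2/2,\,nv-\rho u,\,0\big).
\]

Let $r=|\xi|$. For the linear flow, the transverse part of $\widehat E$ oscillates with frequency $\lambda_b(r):=(1+\ve^{-1}+c_b^2r^2)^{1/2}$. The longitudinal part $Y$ of $(\sqrt\ve\,\widehat v,\widehat u)$ solves $\partial_t^2Y+\mathcal M(r)Y=0$, where
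\begin{equation}\label{M}
\mathcal M(r):=r^2\mathcal D+\mathbf q\mathbf q^{\mathsf T},\qquad\mathcal D:=\operatorname{diag}(T/\ve,1),\qquad\mathbf q:=(\ve^{-1/2},-1)^{\mathsf T}.
\end{equation}
Let $\lambda_i(r)^2<\lambda_e(r)^2$ be the eigenvalues of $\mathcal M(r)$. Then $0<\lambda_i<\lambda_e<\lambda_b$ for $r>0$; further properties are in Lemma \ref{disp}. The nonzero eigenvalues of $A(\xi)$ are
\[
\Lambda_\mu(\xi):=\iota\lambda_\alpha(|\xi|),\qquad\mu=(\alpha,\iota)\in\{i,e,b\}\times\{\pm1\}.
\]
They are simple if $\alpha\ne b$ and double if $\alpha=b$. Let $\Pi_\mu(\xi)$ be the spectral projections, let $\Pi_+:=\sum_\alpha\Pi_{(\alpha,+1)}$, and define the profiles
\[
F_\mu(t):=e^{it\Lambda_\mu(D)}\Pi_\mu(D)U(t).
\]
We call $\mathfrak m$ a \emph{Mikhlin symbol} if $|\partial^\beta\mathfrak m(\xi)|\lesssim_\beta|\xi|^{-|\beta|}$ for all $\beta$.

\begin{proposition}\label{alg}
(i) The $\Pi_\mu$ are Mikhlin symbols, and \eqref{con} is equivalent to $U=\sum_\mu\Pi_\mu(D)U$. For $|\xi|\geq1$, the symbol $\Pi_+(\xi)$ differs by a symbol of order $-1$ from the positive spectral projection $\Pi_+^\infty(\xi)$ of $A_1(\xi)$.

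(ii) If $U=(U_p)_p$ solves \eqref{EM}--\eqref{con}, then
\begin{equation}\label{prof}
\partial_tF_\mu=\sum_{p,q}e^{it\Lambda_\mu(D)}\mathfrak m_\mu^{pq}(D)(U_pU_q),
\end{equation}
where $\mathfrak m_\mu^{pq}/\la\xi\ra$ is a Mikhlin symbol. If $\alpha=i$, so is $\mathfrak m_\mu^{pq}/|\xi|$.
\end{proposition}

\begin{proof}
By Rellich's theorem, the spectral projections of the Hermitian family $A_0+rA_1(e_1)$ extend analytically to $r=0$ and, in the variable $1/r$, to $r=\infty$. Together with rotation invariance this gives the symbol bounds. The constraints are six independent linear conditions on $\widehat U(\xi)\in\mathbb C^{14}$. The corresponding linear forms are conserved by the linear flow, so they vanish on the range of $A(\xi)$. This range has dimension $8$, and (i) follows.

Only the $E$ component of $\mathcal N$ is not a derivative. By the linearized equation for $u$, the $E$ component of a unit eigenvector with eigenvalue $\pm\lambda_i$ is $O(r)$. Since the projections are Hermitian and analytic at $r=0$, this gives (ii).
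\end{proof}

We use the following standard local theory \cite{Ka}; see also \cite[Section 2]{GIP}, where only the positivity of the parameters is used. For $N\geq3$ the system \eqref{EM} is locally well posed in $H^N$ and preserves \eqref{con}. As long as $|n|,|\rho|\leq1/2$,
\begin{equation}\label{std}
\|U(t)\|_{H^N}\lesssim\|U(0)\|_{H^N}\exp\Big(C\int_0^t\|U(s)\|_{W^{1,\infty}}\,ds\Big),
\end{equation}
and the solution can be continued while the right-hand side stays bounded.

\section{Energy estimates without integrable decay}\label{ener}

By Lemma \ref{disp}, the minimum $c_*=\lambda_i'(r_*)$ of $\lambda_i'$ is less than $c_i$. Fix $c_0\in(c_*,c_i)$.

\begin{definition}
Let $\Theta_0(t)\geq0$, and let $\Theta_*(t,x)\geq0$ be bounded. We call $\Theta=\Theta_0+\Theta_*$ a \emph{majorant} on $[0,t_1]\times\R^3$ if $\|\Theta_0\|_{L^1}\leq1$, $\|\Theta_*\|_{L^3_{t,x}}\leq1$, and for every $\omega\in\mathbb S^2$ there is a function $\Theta_\omega$ with
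\[
t\,\Theta_*(t,x)\leq\Theta_\omega(x\cdot\omega/t),\qquad\operatorname{supp}\Theta_\omega\subseteq[-c_0,c_0],\qquad\|\Theta_\omega\|_{L^1(\R)}\leq1.
\]
\end{definition}

\begin{proposition}\label{Energy}
Let $U\in C([0,t_1]:H^N)$ solve \eqref{EM}--\eqref{con}. Assume that
\[
\|U\|_{L^\infty H^N}+\|U\|_{L^3_{t,x}}\leq\delta_1,\qquad|U|+|\nabla U|\leq\delta_1\Theta,
\]
where $\Theta$ is a majorant and $\delta_1$ is small enough. Then, uniformly in $t_1$,
\[
\|U\|_{L^\infty H^N}\lesssim\|U(0)\|_{H^N}+\|U\|_{L^\infty L^2}+\delta_1^2.
\]
\end{proposition}

\begin{proof}
Define the translation invariant norms
\begin{gather*}
\|W\|_\E^2:=\|W\|_{L^\infty L^2}^2+\sup_{y\in\R^3}\iint\Theta(t,x+y)|W|^2\,dxdt,\qquad\|f\|_{\E'}:=\sup_{\|W\|_\E\leq1}\iint|f||W|\,dxdt,\\
\|W\|_\omega^2:=\sup_{|\zeta|\leq c_0,\ s\in\R}\int_0^{t_1}\int_{x\cdot\omega=\zeta t+s}|W|^2\,dx'dt.
\end{gather*}
Fubini's theorem and the Cauchy--Schwarz inequality give
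\begin{equation}\label{e1}
\|W\|_\E\lesssim\|W\|_{L^\infty L^2}+\|W\|_\omega,\qquad\|\Theta(t,x+y)W(t,x+y')\|_{\E'}\leq\|W\|_\E.
\end{equation}
Suppose that $\|K\|_{L^1}+\||y|\nabla K\|_{L^1}\lesssim1$ and that $\phi$ is scalar with $|\nabla\phi|\lesssim\delta_1\Theta$. Then
\begin{equation}\label{e2}
\|K*(\phi\,\partial_jW)-\phi\,K*\partial_jW\|_{\E'}\lesssim\delta_1\|W\|_\E.
\end{equation}
To see this, integrate by parts, write $\phi(x-y)-\phi(x)$ as an integral of $\nabla\phi$, and use \eqref{e1}.

Let $P_k$ be the Littlewood--Paley projections. Put $\epsilon_k:=\|P_kU\|_\E$ and $\widetilde\epsilon_k:=\sum_{k'\geq k-5}\epsilon_{k'}$. We claim that, for a large constant $k_0$,
\begin{equation}\label{e3}
\epsilon_k\lesssim\|P_kU(0)\|_{L^2}+\delta_1\widetilde\epsilon_k\qquad\text{if }k\geq k_0.
\end{equation}
H\"older's inequality in $L^3$ gives $\epsilon_k\lesssim\delta_1$ for all $k$, and the sequence $2^{Nk}\epsilon_k$ is bounded because $t_1<\infty$. Iterating \eqref{e3} therefore gives $\|2^{Nk}\epsilon_k\|_{\ell^2(k\geq k_0)}\lesssim\|U(0)\|_{H^N}+\delta_1^2$, which proves the proposition. It remains to prove \eqref{e3}.

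{\bf Step 1.} Let $W=P_kU$, and let $\mathcal L$ be the operator on the left of \eqref{ql}. Then $\mathcal LW$ is a sum of terms $[P_k,\phi]\partial_j\phi'$ and $P_k(\phi\phi')$, where $\phi,\phi'$ are components of $U$. The contribution of $P_{\geq k-5}\phi'$ is estimated by \eqref{e1}--\eqref{e2}. The remaining terms are $P_k(P_{[k-3,k+3]}\phi\cdot\partial^\beta P_{<k-5}\phi')$ with $|\beta|\leq1$, and here the second factor is bounded by an average of translates of $C\delta_1\Theta$. Hence $\|\mathcal LW\|_{\E'}\lesssim\delta_1\widetilde\epsilon_k$.

Divide the two density components of $W$ by $\sqrt{1+n}$ and $\sqrt{1+\rho}$, and call the result $\widetilde W$. Then
\[
\|\widetilde{\mathcal L}\widetilde W\|_{\E'}\lesssim\delta_1\widetilde\epsilon_k,\qquad\widetilde{\mathcal L}:=\partial_t+iA(D)+\sum_j\widetilde M(e_j)\partial_j.
\]
Here $\widetilde M(\xi)$ equals $v\cdot\xi+(\sqrt{1+n}-1)A_1(\xi)$ on the electron block, equals $u\cdot\xi+(\sqrt{1+\rho}-1)A_1(\xi)$ on the ion block, and vanishes on the Maxwell block. So $\widetilde M$ is a sum of terms $\phi(t,x)\mathsf B(\xi)$, where $\phi$ is scalar, $|\phi|+|\nabla\phi|\lesssim\delta_1\Theta$, and $\mathsf B(\xi)$ is symmetric and commutes with $A_1(\xi)$.

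{\bf Step 2.} Let $\sum_\omega\chi_\omega=1$ be a finite partition of unity into cones of small aperture $\eta_0$ around unit vectors $\omega$. Put
\[
\mathcal P_\omega:=\chi_\omega(D)P_{[k-2,k+2]}\Pi_+(D),\qquad Y=Y_\omega:=\mathcal P_\omega\widetilde W.
\]
Since $W$ is real and satisfies \eqref{con}, we have $W=2\operatorname{Re}\sum_\omega\mathcal P_\omega W$. Since $|W-\widetilde W|\lesssim\delta_1|W|$, it follows that $\epsilon_k\approx\sum_\omega\|Y_\omega\|_\E$.

The operator $\mathcal P_\omega$ commutes with $A(D)$. Also $[\phi\mathsf B(D),\mathcal P_\omega]=[\phi,\mathcal P_\omega]\mathsf B(D)+\phi[\mathsf B(D),\mathcal P_\omega]$. The last commutator has a kernel bounded in $L^1$, because $\mathsf B$ commutes with $\Pi_+^\infty$. Thus $\|\widetilde{\mathcal L}Y\|_{\E'}\lesssim\delta_1\widetilde\epsilon_k$ by \eqref{e1}--\eqref{e2}.

{\bf Step 3.} We integrate the energy identity for $\widetilde{\mathcal L}$ over $\R^3$ and over $\{x\cdot\omega>\zeta t+s\}$, where $|\zeta|\leq c_0$. This gives
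\begin{multline*}
\|Y\|_{L^\infty L^2}^2+\Big|\int_0^{t_1}\!\!\int_{x\cdot\omega=\zeta t+s}\big\la(A_1(\omega)+\widetilde M(\omega)-\zeta)Y,Y\big\ra\,dx'dt\Big|\\
\lesssim\|W(0)\|_{L^2}^2+\delta_1\widetilde\epsilon_k\epsilon_k.
\end{multline*}
The integrand is at least $(c_i-c_0-C\delta_1)|Y|^2-C|Y'|^2$, where
\[
Y':=(1-\Pi_+^\infty(\omega))Y=(\Pi_+(D)-\Pi_+^\infty(\omega))Y.
\]
On the support of $\widehat Y$, the last symbol agrees with $O(\eta_0+2^{-k})$ times a bump function adapted to a box of size $2^k\times\eta_02^k\times\eta_02^k$. Hence $\|Y'\|_\omega\leq C(\eta_0+2^{-k})\|Y\|_\omega$, with $C$ independent of $\eta_0$. For $\eta_0$ small and $k_0$ large we can absorb this term, and \eqref{e1} gives $\|Y\|_\E^2\lesssim\|W(0)\|_{L^2}^2+\delta_1\widetilde\epsilon_k\epsilon_k$. Summing over $\omega$ proves \eqref{e3}.
\end{proof}

\section{Main definitions and the bootstrap proposition}\label{defs}

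\begin{definition}
For a large constant $\gamma$, fixed in Section \ref{part1}, let
\[
w(r):=(1+r)^{1/2}\log^\gamma(2+r),\qquad\|f\|_Z:=\|w(|x|)\la D\ra^{12}f\|_{L^2}.
\]
If $g$ maps an interval $I$ into a Hilbert space $\mathcal H$, let
\[
\|g\|_{V(I,\mathcal H)}:=\sup_{t\in I}\|g(t)\|_{\mathcal H}+\sup_{s_0<s_1<\cdots}\Big(\sum_j\|g(s_{j+1})-g(s_j)\|_{\mathcal H}^2\Big)^{1/2}.
\]
Given $t_1$, let $I_0:=[0,2]\cap[0,t_1]$ and $I_m:=[2^m,2^{m+1}]\cap[0,t_1]$ for $m\geq1$. Define
\[
\|U\|_X:=\|U\|_{L^\infty H^N}+\sup_{\mu,m}\Big(\|F_\mu\|_{V(I_m,Z)}+2^{m/3}\|\partial_tF_\mu\|_{L^2(I_m:H^{12})}\Big).
\]
\end{definition}

For $S\geq1$ put $w_S(x):=w(S+|x|)$. Mikhlin multipliers are bounded with the weights $w$ and $w_S$, uniformly in $S$, since $w_S^2$ is an $A_2$ weight. Moreover,
\begin{equation}\label{wS}
\|w_Se^{it\Lambda_\mu(D)}f\|_{L^2}\lesssim\|w_Sf\|_{L^2}\lesssim w(S)\|wf\|_{L^2},\qquad|t|\leq4S.
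\end{equation}
Indeed, $\nabla\Lambda_\mu$ is bounded, so the first inequality holds for the weights $1$ and $S+|x|$. It follows for $w_S$ by Schur's test on dyadic annuli.

Decompose a product dyadically and put the factor of lower frequency, with the weight, in $L^\infty$. By \eqref{wS} and the Sobolev inequality, for $t\leq4S$, the terms of $U_pU_q$ whose larger input frequency is about $H\geq1$ contribute at most
\begin{equation}\label{crude}
Cw(S)H^{13-N}\|U(t)\|_{H^N}\sup_\mu\|F_\mu(t)\|_Z
\end{equation}
to $\|\partial_tF_\mu(t)\|_Z$. The same holds uniformly for the truncated weights $\min(w,L)$. By Gronwall's inequality, $\|U\|_X$ is therefore finite and continuous in $t_1$ for every $H^N$ solution with data in $Z$.

\begin{proposition}\label{Boot}
Let $N\geq200$, and let $U$ solve \eqref{EM}--\eqref{con} on $[0,t_1]$ with $\|U\|_X\leq\delta_1\leq1$.

(i) There is a majorant $\Theta$ such that $|U|+|\nabla U|\lesssim\delta_1\Theta$. Moreover, for all $m$,
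\[
\|U\|_{L^3_{t,x}}+2^{m/3}\|U\|_{L^2(I_m:L^\infty)}+2^{m/2}\|U\|_{L^\infty(I_m:W^{4,\infty})}\lesssim\delta_1.
\]

(ii) For all $\mu$ and $m$, $\ \|F_\mu-F_\mu(\min I_m)\|_{V(I_m,Z)}\lesssim\delta_1^2(1+m)^{-2}$.
\end{proposition}

\subsection{Proof of Theorem \ref{Main}}
By \eqref{data}, $\|F_\mu(0)\|_Z\lesssim\delta$. Suppose that $\|U\|_X\leq\delta_1$ on $[0,t_1]$, with $\delta_1$ small. Summing (ii) gives $\|F_\mu\|_{V(I_m,Z)}\lesssim\delta+\delta_1^2$, hence the same bound for $\|U\|_{L^\infty L^2}$. By (i) and Proposition \ref{Energy}, $\|U\|_{L^\infty H^N}\lesssim\delta+\delta_1^2$. Since $\|\partial_tF_\mu\|_{H^{12}}\lesssim\|U\|_{L^\infty}\|U\|_{H^{13}}$, part (i) bounds the last term in $\|U\|_X$ by $C\delta_1^2$.

Thus $\|U\|_X\lesssim\delta+\delta_1^2$. By continuity the solution is global and $\|U\|_X\lesssim\delta$. Part (i) gives \eqref{concl}. By (ii) the profiles converge in $Z$, and hence in $H^{N-1}$ by interpolation. \qed

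\section{Proof of Proposition \ref{Boot}, I: reductions and nonresonant interactions}\label{part1}

Bounded values of $m$ are covered by \eqref{crude} and the Sobolev inequality. So let $m$ be large, let $S:=2^m$, and divide $U$ and $F_\mu$ by $\delta_1$. Time norms are taken on $I_m$, and $V:=V(I_m,L^2)$.

We write $x\lessapprox y$ if $x\lesssim m^Cy$ with $C$ \emph{independent of $\gamma$}; the implicit constant may depend on $\gamma$. A term is \emph{negligible} if it is $O(S^{-M})$ for every $M$, even after multiplication by any power of $\la x\ra$. We omit such terms. All cutoff functions are of Gevrey class $2$, so that Lemma \ref{nsp} applies. We fix one such function $\psi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

\subsection{Decomposition into atoms}

Fix a small constant $\eta>0$. For each $\mu=(\alpha,\iota)$ write $1=\sum a(\xi)^2$, where the $a$ are radial cutoffs called \emph{blocks}. Each block carries two dyadic numbers $H,h\geq1$, equal to $1$ unless specified:
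\begin{itemize}
\item for every $\alpha$, there are blocks supported in $|\xi|\approx H$;
\item for $\alpha\in\{e,b\}$, there is a \emph{central} block supported in a ball around $0$;
\item for $\alpha=i$, there are blocks supported in $|\xi|\approx1/h$, and one \emph{degenerate} block supported in $||\xi|-r_*|\leq\eta$. The other ion blocks vanish for $||\xi|-r_*|\leq\eta/2$.
\end{itemize}
All blocks except the degenerate ones are called \emph{regular}. We choose $\eta$ so that Lemma \ref{res}(ii) holds and $\lambda_i'+2\eta<c_0$ on the degenerate block. By Lemma \ref{nsp}, if $h\leq S^{4/5}$ and $|t|\leq4S$, the kernel of $e^{it\Lambda_\mu(D)}a(D)$ is negligible for
\begin{equation}\label{speed}
|x|\geq|t|\sup_{\operatorname{supp}a}|\nabla\Lambda_\mu|+\eta S.
\end{equation}

For each block let $\sum_{R\geq h}\chi_R=1$ be a dyadic partition of unity, with $\chi_R$ supported in $|x|\leq R$, and in $|x|\geq R/4$ if $R>h$. An \emph{atom} and its \emph{wave} are
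\[
g:=H^{12}\chi_R\,a(D)F_\mu,\qquad f:=e^{-it\Lambda_\mu(D)}a(D)g,
\]
where $H\leq S^{1/100}$, $h\leq S^{4/5}$, and $h\leq R\leq S^4$. There are $O(m^2)$ atoms. Using Bernstein's inequality when $R=h$, we have
\begin{equation}\label{atom}
\|g\|_V\lesssim1/w(R),\qquad\|\partial_tg\|_{L^2L^2}\lesssim S^{-1/3},
\end{equation}
and the same bounds hold for $H^{-1}\nabla g$. We decompose
\begin{equation}\label{dec}
U=\sum H^{-12}f+U_{\rm hi}+U_{\rm rem},\qquad\|U_{\rm hi}\|_{H^{14}}+\|U_{\rm rem}\|_{W^{12,\infty}}\lesssim S^{-8/5}.
\end{equation}
Here $U_{\rm hi}$ contains the blocks with $H>S^{1/100}$. The term $U_{\rm rem}$ contains the other pieces with $R>S^4$, and the blocks with $h>S^{4/5}$, each of which is $O(h^{-2})$ in $L^\infty$.

\subsubsection*{Step functions}
For $g=\sum_j\mathbf 1_{J_j}(t)g_j$ with disjoint intervals $J_j$, let $\|g\|_{\ell^2}^2:=\sum_j\|g_j\|_{L^2}^2$. The estimates of Lemma \ref{lin} extend to such $g$, with the $\ell^2$ norm on the right.

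Given an atom $g$, cut $I_m$ into $2^l$ equal intervals, and let $g^{(l)}$ agree with $g$ at their left endpoints and be constant on each of them. Then $\|g^{(l)}-g^{(l-1)}\|_{\ell^2}\leq\|g\|_V$, and $g-g^{(m^2)}$ is negligible by \eqref{atom}. So every atom is a sum of $O(m^2)$ step functions supported in $|x|\leq R$, each of $\ell^2$ norm $O(1/w(R))$. Let
\begin{equation}\label{Gamma}
\theta:=\min(R/S,1),\qquad\Gamma:=\begin{cases}H^5\theta&\text{for regular blocks},\\ \theta^{1/2}&\text{for degenerate blocks}.\end{cases}
\end{equation}
Lemma \ref{lin} gives in particular
\begin{equation}\label{L2Li}
\|f\|_{L^2L^\infty}\lessapprox\Gamma^{1/2}\frac{\min(1,R/\sqrt S)}{w(R)}\lesssim H^{5/2}\min\big(S^{-3/8},S^{-5/8}R^{1/2}\big).
\end{equation}

\subsection{Proof of part (i)}
The $L^2L^\infty$ bound follows from \eqref{dec} and \eqref{L2Li}. Next,
\[
\|f\|_{L^3_{t,x}}^3\leq S^{1/2}\|f\|_{L^2L^\infty}\|f\|_{L^\infty L^2}^2\lessapprox H^{5/2}S^{-1/8},
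\]
and the remainders in \eqref{dec} satisfy better bounds. This is summable in $m$. Lemma \ref{lin} also gives $\|f\|_{L^\infty}\lesssim\theta\Gamma^{1/2}/w(R)\lesssim H^{5/2}/w(S)$, which implies the $W^{4,\infty}$ bound.

If the block is regular, or if $R\geq\eta S$, then \eqref{L2Li} gives $\|f\|_{L^1W^{1,\infty}}\lessapprox H^{7/2}m^{-\gamma}$. These waves and the remainders go into $\Theta_0$. The other waves are negligible for $|x|\geq c_0t$, by \eqref{speed}. In the coordinates \eqref{coord}, for any $\omega$, Lemma \ref{lin} shows that they satisfy
\[
\big\|\mathbf 1_{|x|\leq c_0t}(|f|+|\nabla f|)\big\|_{L^1_zL^\infty_{t,x'}}\lessapprox S^{1/2}\theta^{3/4}/w(R)\lesssim m^{-\gamma}.
\]
Let $\Theta_*$ be the sum of the functions on the left, over these atoms and over $m$. Since $z=S\,x\cdot\omega/t$, the function $\zeta\mapsto\sup_{x\cdot\omega=\zeta t}t\Theta_*(t,x)$ has integral $\lesssim\sum_mm^{C-\gamma}$. For large $\gamma$, a constant multiple of $\Theta_0+\Theta_*$ is therefore a majorant. \qed

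\subsection{Reduction of part (ii)}

We integrate \eqref{prof} and use \eqref{wS}. By Proposition \ref{alg}(ii), the ion outputs with $h>S^{4/5}$ contribute
\[
\lesssim S^{-4/5}\|U\|_{L^1L^\infty}\,w(S)\lesssim S^{-1/10}.
\]
For the other outputs we insert \eqref{dec}. By \eqref{crude}, the products containing $U_{\rm hi}$ contribute $\lesssim Sw(S)S^{-187/100}$. The other products containing $U_{\rm rem}$ have frequency $\lesssim S^{1/100}$ and contribute $\lessapprox Sw(S)S^{1/100-8/5}$. All these bounds are negative powers of $S$.

There remain $O(m^5)$ terms
\begin{equation}\label{G}
G(t):=\int_S^te^{is\Lambda_\mu(D)}a(D)(f_1f_2)(s)\,ds,
\end{equation}
where $f_1,f_2$ are components of waves. We mark their parameters with the indices $1,2$, and assume $R_1\leq R_2$. From now on $h\leq S^{4/5}$ is the parameter of the output block $a$, and
\[
H:=\max(H_1,H_2),\qquad H':=\min(H_1,H_2).
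\]
The output frequency is $\lesssim H$, so $\la\xi\ra^{12}\mathfrak m^{pq}_\mu a$ is $H^{13}h^{-1}$ times a Mikhlin symbol. Part (ii) therefore follows, for $\gamma$ large enough, from the next proposition.

\begin{proposition}\label{Red}
We have $\ \mathcal J:=H(H')^{-12}h^{-1}\|wG\|_V\lessapprox m^{-\gamma}$.
\end{proposition}

\subsection{Two bilinear estimates}

Let $\|G\|_*^2:=\int(|x|+\sqrt S)|G|^2dx$, and let $V_*$ be the corresponding variation norm. The first estimate uses no information on the resonances.

\begin{lemma}\label{trans}
Suppose that $f_1$ in \eqref{G} is the wave of a step function $g_1$, with $R_1\leq S$. Then, for an arbitrary function $f_2$,
\[
\|G\|_{V_*}\lessapprox h^{1/4}(SR_1\Gamma_1)^{1/2}\|g_1\|_{\ell^2}\|f_2\|_{L^\infty L^2}.
\]
This also holds with the replacements in Lemma \ref{lin}(ii).
\end{lemma}

\begin{proof}
By \eqref{speed}, $G$ is negligible for $|x|\geq CS$. In the region $|x|\leq m^2\sqrt{Sh}$ we use Minkowski's inequality. Each larger dyadic annulus $|x|\approx R$ is covered by three sets $|x\cdot\omega|\gtrsim R$, with $\omega\in\{e_1,e_2,e_3\}$, and there we use the dual form of Lemma \ref{LS}. Thus
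\[
\|G\|_{V_*}\lessapprox(Sh)^{1/4}\|f_1f_2\|_{L^1L^2}+S^{1/2}\max_\omega\|f_1f_2\|_{L^1_zL^2_{t,x'}}.
\]
This controls the variation because both norms on the right satisfy $\sum_j\|\mathbf 1_{J_j}F\|^2\leq\|F\|^2$ for disjoint time intervals $J_j$. By H\"older's inequality the right-hand side is
\[
\lesssim h^{1/4}\big(S^{3/4}\|f_1\|_{L^2L^\infty}+S\max_\omega\|f_1\|_{L^2_zL^\infty_{t,x'}}\big)\|f_2\|_{L^\infty L^2}.
\]
Now apply Lemma \ref{lin} and the inequality $\min(1,R_1/\sqrt S)\leq R_1^{1/2}S^{-1/4}$.
\end{proof}

For input frequencies $\xi_1,\xi_2$ and $\xi=\xi_1+\xi_2$, put
\begin{equation}\label{phase}
\Phi:=\Lambda_\mu(\xi)-\Lambda_{\mu_1}(\xi_1)-\Lambda_{\mu_2}(\xi_2),\qquad\Xi:=\nabla\Lambda_{\mu_1}(\xi_1)-\nabla\Lambda_{\mu_2}(\xi_2).
\end{equation}
Then $\Xi$ is the gradient of $\Phi$ in $\xi_2$ for fixed $\xi$, and
\begin{equation}\label{Ghat}
\widehat G(t,\xi)=c\,a(\xi)\int_S^t\!\int_{\R^3}e^{is\Phi}(a_1\widehat g_1)(s,\xi-\xi_2)\,(a_2\widehat g_2)(s,\xi_2)\,d\xi_2ds.
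\end{equation}
Given $\nu$ with $S^{-4/5}\lesssim\nu\leq1$, define $G^{\rm res}$ by inserting the factor $\psi(\Phi/\nu)$ in \eqref{Ghat}.

As in \cite{DIP}, we write functions of $\Phi$ as superpositions of the factors $e^{i\tau\Phi}$. Inserting $e^{i\tau\Phi}$ only shifts the time in the three propagators by $\tau$. In our applications the range $|\tau|\geq m^4/\nu$ is negligible, and for smaller $\tau$ all the estimates above still hold. In particular, Lemma \ref{trans} applies to $G^{\rm res}$.

\begin{lemma}\label{NF}
Assume $R_2\leq S^{29/30}$.

(i) If $h\nu\gtrsim S^{-1/100}$, then $G-G^{\rm res}$ contributes $O(S^{-1/20})$ to $\mathcal J$.

(ii) If $|\Xi|\gtrsim S^{-1/100}$ on the support of its integrand, then $G^{\rm res}$ is negligible. This remains true if the integrand contains a further cutoff at a scale $\gtrsim S^{-1/100}$.
\end{lemma}

\begin{proof}
Part (ii) follows from Lemma \ref{nsp} with $K\approx S^{99/100}$ and $\ell=S^{-29/30}$.

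For (i), let $\mathcal B_\tau(t)$ be the integrand of \eqref{G} with the factor $e^{i\tau\Phi}$ inserted. Write
\[
\frac{1-\psi(\Phi/\nu)}{i\Phi}=\int_\R k(\nu\tau)e^{i\tau\Phi}\,d\tau,\qquad|k(s)|\lesssim e^{-c|s|^{1/2}},
\]
and put $Y:=\int k(\nu\tau)\mathcal B_\tau\,d\tau$ and $\widetilde G:=G-G^{\rm res}$. Then $\partial_tY=\partial_t\widetilde G+\mathcal C$, where $\mathcal C$ consists of the terms in which the derivative falls on $g_1$ or $g_2$. By \eqref{atom}, \eqref{L2Li}, and $R_1\leq R_2$,
\[
\nu\|Y\|_{L^2L^2}+\|\partial_t\widetilde G\|_{L^2L^2}\lessapprox H^{5/2}S^{-5/8},\qquad\nu\|\mathcal C\|_{L^1L^2}\lessapprox H^{5/2}S^{-3/8-1/3}.
\]
The increment of $\widetilde G$ over an interval $J$ is bounded by a constant times
\[
\|Y\|_{L^2(J:L^2)}+\|\partial_t\widetilde G\|_{L^2(J:L^2)}+\|\mathcal C\|_{L^1(J:L^2)}.
\]
This is clear if $|J|\leq1$. Otherwise we integrate the identity for $\partial_tY$, and bound $Y$ at each endpoint of $J$ by averaging over a unit subinterval. Hence $\|\widetilde G\|_V\lessapprox\nu^{-1}H^{5/2}S^{-5/8}$. Since $\widetilde G$ is negligible for $|x|\geq CS$, it contributes $\lessapprox m^\gamma(h\nu)^{-1}H^{7/2}S^{-1/8}$ to $\mathcal J$, which suffices.
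\end{proof}

\subsection{Interactions that gain a power of $S$}

\begin{lemma}\label{easy}
Proposition \ref{Red} holds if $R_2\geq S^{29/30}$.
\end{lemma}

\begin{proof}
{\bf Case 1:} $\theta_1\theta_2\geq S^{-1/4}$. By \eqref{K43} and a $TT^*$ argument, free waves of frequency $\lesssim H$ and unit $L^2$ norm have $L^2_tL^8_x$ norm $\lessapprox H^{9/8}$. We use the dual estimate for $G$, and interpolate with $L^2_{t,x}$ for $f_1$:
\[
\|G\|_V\lessapprox H^{9/8}\|f_1\|_{L^2L^{8/3}}\|f_2\|_{L^\infty L^2}\lessapprox\frac{H^{3/2}S^{1/3}}{w(R_1)w(R_2)}.
\]
Since $G$ is negligible for $|x|\geq C(S+R_2)$,
\[
\mathcal J\lessapprox m^\gamma H^{5/2}S^{-1/6}(\theta_1\theta_2)^{-1/2}\leq m^\gamma S^{-1/60}.
\]

{\bf Case 2:} $\theta_1\theta_2\leq S^{-1/4}$. Then $R_1\leq S$ and $\theta_2\geq S^{-1/30}$. Since $\Gamma_1\leq H^5\theta_1^{1/2}$, Lemma \ref{trans} gives
\[
\mathcal J\lessapprox m^\gamma H^{7/2}\theta_1^{1/4}\theta_2^{-1/2}\leq m^\gamma S^{7/200-1/16+1/40}=m^\gamma S^{-1/400}.\qedhere
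\]
\end{proof}

\begin{lemma}\label{nonres}
Proposition \ref{Red} holds if $R_2\leq S^{29/30}$ and either

(a) $H\geq C_1(H')^3$, with $C_1$ a large constant, or

(b) the block $a_1$ is degenerate and $\alpha_2=i$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{NF} with $\nu=cS^{-1/100}$ in case (a) and $\nu=c/h$ in case (b), where $c$ is small. The required lower bound for $|\Xi|$ on the set $|\Phi|\leq2\nu$ is given by Lemma \ref{res}(i) and (ii) respectively.
\end{proof}

\section{Proof of Proposition \ref{Boot}, II: resonant interactions}\label{part2}

It remains to prove Proposition \ref{Red} when
\begin{equation}\label{rem}
R_2\leq S^{29/30},\qquad H\lesssim(H')^3,\qquad a_1\text{ is regular or }\alpha_2\in\{e,b\}.
\end{equation}
In this range
\begin{equation}\label{JK}
\mathcal J\lesssim m^\gamma H^{-3}h^{-1}\|G\|_{V_*}.
\end{equation}
Let $\mathcal K$ be the supremum of $H^{-3}h^{-1}(R_1R_2)^{-1/2}\|G\|_{V_*}$ over all step functions $g_1,g_2$, supported in $|x|\leq R_1$ and $|x|\leq R_2$, of $\ell^2$ norm at most $1$. Then
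\begin{equation}\label{JK2}
\mathcal J\lessapprox\frac{m^\gamma\,\mathcal K}{\log^\gamma(2+R_1)\log^\gamma(2+R_2)}.
\end{equation}

\begin{lemma}\label{crit}
Under \eqref{rem}, $\ \mathcal K^2\lessapprox\min\big(1,\,R_1\max(\theta_2,1/R_2)^{1/2}\big)$.
\end{lemma}

\begin{proof}
If $a_1$ is regular, Lemma \ref{trans} gives $\mathcal K^2\lessapprox R_1/R_2$, which suffices. Assume that $a_1$ is degenerate and $\alpha_2\in\{e,b\}$.

{\bf Step 1.} Let $\ell:=m^4\max(\theta_2,S^{-1/2})$. Cut $a_1$ into pieces supported in the shells $||\xi_1|-r_l|\leq\ell$, where $r_l=l\ell$, and write $G=\sum_lG_l$ accordingly. We have $S\ell\min(\ell,1/R_2)\geq m^4$. By Lemma \ref{nsp}, the region $|\Xi|\geq\ell$ is therefore negligible in each $G_l$.

By Lemma \ref{disp}, $\nabla\Lambda_{\mu_2}$ is a diffeomorphism onto a ball of radius larger than $\sup\lambda_i'$. Let $\tau:=(\lambda_{\alpha_2}')^{-1}\circ\lambda_i'$ and $\iota:=\iota_1\iota_2$. If $|\Xi|\leq\ell$, then $\xi_2=\iota\tau(|\xi_1|)\xi_1/|\xi_1|+O(\ell)$, and so
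\[
|\xi_2|=\tau(r_l)+O(\ell),\qquad|\xi|=|r_l+\iota\tau(r_l)|+O(\ell).
\]
We may thus restrict $\widehat g_2$ and $\widehat G_l$ to these shells by cutoffs at scale $\ell$. Such cutoffs are bounded for $\|\cdot\|_*$, because $\ell\geq S^{-1/2}$.

Since $|\tau'(r)|\approx|r-r_*|$, the output shells have bounded overlap if $\eta$ is small. The formula
\[
\|G\|_*^2\approx\sqrt S\,\|\widehat G\|_{L^2}^2+\iint\frac{|\widehat G(\xi)-\widehat G(\xi')|^2}{|\xi-\xi'|^4}\,d\xi d\xi'
\]
then shows that $\|G\|_{V_*}^2\lesssim\sum_l\|G_l\|_{V_*}^2$.

{\bf Step 2.} We apply Lemma \ref{trans} to each $G_l$, with $\Gamma_1=\ell$, and obtain
\[
\mathcal K^2\lessapprox\frac{S\ell}{R_2}\sum_lb_l^2d_l^2.
\]
Here $d_l$ is the $\ell^2$ norm of $\widehat g_2$ on the shell $||\xi_2|-\tau(r_l)|\lesssim\ell$. The number $b_l$ is $\min(1,R_1\ell)^{1/2}$ times the $\ell^2$ norm of $\widehat g_1$ on the shell $||\xi_1|-r_l|\lesssim\ell+1/R_1$. Using \eqref{trace}, we have
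\[
\sum_lb_l^2\lesssim1,\qquad b_l^2\lesssim R_1\ell,\qquad\frac{S\ell}{R_2}d_l^2\lesssim\frac{S\ell}{R_2}\min(1,R_2\ell)\lessapprox1.
\]
Hence $\mathcal K\lessapprox1$.

For the other bound let $\kappa:=m^4\max(\theta_2,1/R_2)^{1/2}\geq\ell$. The $O(\kappa/\ell)$ indices with $|r_l-r_*|\leq\kappa$ contribute $\lessapprox R_1\kappa$. For the other indices the shells for $\xi_2$ overlap $O(1/\kappa)$ times, so $\sum d_l^2\lesssim1/\kappa$. These indices contribute $\lessapprox R_1S\ell^2/(R_2\kappa)=R_1\kappa$.
\end{proof}

\subsection{Proof of Proposition \ref{Red}}

Let $M\geq1$ and $\mathcal R$ be as in Lemma \ref{res}(iii), and put $\beta_0:=1/(2000M)$. By Lemmas \ref{easy} and \ref{nonres} we may assume \eqref{rem}.

{\bf Case 1:} $R_1\geq S^{\beta_0}$. Both logarithms in \eqref{JK2} are $\gtrsim m$. So $\mathcal J\lessapprox m^{-\gamma}$, by Lemma \ref{crit}.

{\bf Case 2:} $R_1\leq S^{\beta_0}$ and $R_2\geq S^{4\beta_0}$. Lemma \ref{crit} gives $\mathcal K^2\lessapprox S^{-\beta_0}$, which suffices.

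{\bf Case 3:} $R_2\leq S^{4\beta_0}$. At least one input block is regular. Call its index $j$ and the other index $j'$. By \eqref{JK} and Lemma \ref{trans}, applied with $f_j$ in the role of $f_1$,
\begin{equation}\label{last}
\mathcal J\lessapprox m^\gamma H^{-1/2}h^{-3/4}S^{4\beta_0}\|f_{j'}\|_{L^\infty L^2}.
\end{equation}
Let $\kappa:=S^{-20\beta_0}$. If $\max(H,h)\geq1/\kappa$, this suffices.

Otherwise we apply Lemma \ref{NF} with $\nu=cS^{-1/100}=c\kappa^M$, and it remains to treat $G^{\rm res}$. Split $\widehat g_{j'}$ smoothly into a part where $\operatorname{dist}(|\xi_{j'}|,\mathcal R)\geq\kappa$ and a part where this distance is at most $2\kappa$. Note that $h_1,h_2\leq R_2\leq1/\kappa$. For the first part, Lemma \ref{res}(iii) gives $|\Xi|\gtrsim S^{-1/100}$ on the set $|\Phi|\leq2\nu$, so its contribution is negligible. By \eqref{trace}, the second part has $L^\infty L^2$ norm $\lesssim(R_2\kappa)^{1/2}\leq S^{-8\beta_0}$. The bound \eqref{last} for $G^{\rm res}$ shows that it contributes $\lessapprox m^\gamma S^{-4\beta_0}$.

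This proves Proposition \ref{Red}, and with it Proposition \ref{Boot} and Theorem \ref{Main}. \qed

\section{Proof of Theorem \ref{Inst}}\label{inst}

It suffices to find data of size $O(\delta)$, for $\delta\leq1$, for which the final norm is arbitrarily large. Let $(n_+,v_+)$ be the density perturbation and the velocity of the fluid whose sound speed is $c_e$. For $U$ small, the principal symbol of \eqref{ql} has the simple eigenvalue
\[
p(t,x,\xi)=v_+\cdot\xi+c_e\sqrt{1+n_+}\,|\xi|.
\]
Put $\mathfrak c(t,x):=p(t,x,e_1)$. Then $\mathfrak c=c_e+\mathfrak l(U)+O(|U|^2)$, where $\mathfrak l(U):=v_+\cdot e_1+c_en_+/2$. We choose three large parameters $J,S,L$, in this order, and set $t_1:=2^JS$.

{\bf Step 1: a focused ion wave.} Let $\mathsf b\geq0$ be a Schwartz function on $\R$, with $\int_0^1\mathsf b=1$ and $\widehat{\mathsf b}$ supported in $[-1,1]$. Put
\[
\mathsf a(t):=\delta J^{-1/2}\sum_{j=1}^J(2^jS)^{-1}\mathsf b\big(t/(2^jS)\big).
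\]
Then $0\leq\mathsf a(t)\lesssim\delta J^{-1/2}(S+|t|)^{-1}\la t/t_1\ra^{-2}$, and
\begin{equation}\label{aa}
\|\la t\ra^{1/2}\mathsf a\|_{L^2}\lesssim\delta,\qquad\|\mathsf a\|_{L^2}\lesssim S^{-1/2},\qquad\int_0^{t_1}\mathsf a\,dt\approx\|\mathsf a\|_{L^1}\approx\delta\sqrt J.
\end{equation}

Write $\xi=(\xi_1,\xi')$ and let $\phi(\xi):=c_e\xi_1-\lambda_i(|\xi|)$. By Lemma \ref{disp}, $\partial_1\phi\gtrsim1$. So $(\phi,\xi')$ are coordinates on $\{1\leq|\xi'|\leq2\}$, and $\{\phi=0\}$ is a graph $\xi_1=k_0(\xi')>0$. Let $\chi(\xi')\geq0$ be smooth, radial, and supported in this annulus, with $\int\chi=1$.

Both components of the eigenvectors of \eqref{M} are nonzero. So $A(\xi)$ has an eigenvector $\mathbf e(\xi)$ with eigenvalue $\lambda_i$ and $n_+=1$. The continuity equation gives $\mathfrak l(\mathbf e)=\lambda_i\xi_1/|\xi|^2+c_e/2$, which is positive for $\xi_1>0$. Define
\[
U_{\rm lin}(t,x):=\operatorname{Re}\frac{i}{2\pi}\int e^{i(x\cdot\xi-t\lambda_i(|\xi|))}\,\widehat{\mathsf a}(\phi(\xi))\,\chi(\xi')\,\partial_1\phi(\xi)\,\frac{\mathbf e(\xi)}{\mathfrak l(\mathbf e(\xi))}\,d\xi.
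\]
This is an axisymmetric solution of the linearized system, and it satisfies \eqref{con}. Its frequencies lie in a fixed compact set. Since $\|\widehat{\mathsf a}\|_{H^{1/2}}\lesssim\delta$, we have
\[
\|\la x\ra^{1/2}U_{\rm lin}(0)\|_{H^N}\lesssim\delta,\qquad\|U_{\rm lin}(0)\|_{H^s}\lesssim_sS^{-1/2},
\]
uniformly in $J$ and $S$. At the point $x=(c_et+y)e_1$ the phase is $t\phi+y\xi_1$, and $|\phi|\leq1/S$ on the support. Therefore
\begin{equation}\label{axis}
\mathfrak l(U_{\rm lin})(t,(c_et+y)e_1)=-\mathsf a(t)\mathsf p(y)+O_J(S^{-2}),\qquad\mathsf p(y):=\int\sin(yk_0)\chi\,d\xi',
\end{equation}
in $C^1(|y|\leq1)$. Note that $\mathsf p(0)=0$ and $\mathsf p'(0)>0$.

{\bf Step 2: the nonlinear background.} Let $U$ be the solution with data $U_{\rm lin}(0)$. We claim that, for large $S$, it exists on $[0,t_1]$ and
\begin{equation}\label{appr}
\|U\|_{L^\infty H^s}\lesssim_{J,s}S^{-1/2},\qquad\|U-U_{\rm lin}\|_{L^1W^{1,\infty}}\lesssim_JS^{-1/10}.
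\end{equation}
By \eqref{K43} and a $TT^*$ argument, $\|U_{\rm lin}\|_{L^2W^{1,\infty}}\lesssim S^{-1/2}$. Hence $\|U_{\rm lin}\|_{L^1W^{1,\infty}}\lesssim_J1$ on $[0,t_1]$. As long as the second norm in \eqref{appr} is at most $1$, the first bound follows from \eqref{std}.

Interpolating \eqref{K43} with the $L^2$ bound and using Bernstein's inequality, we get
\[
\|e^{-it\Lambda_\mu(D)}\Pi_\mu(D)f\|_{W^{1,\infty}}\lesssim\la t\ra^{-16/15}\|f\|_{W^{4,10/9}}.
\]
Also $\|\mathcal N(U)\|_{W^{4,10/9}}\lesssim\|U\|_{H^5}\|U\|_{L^{5/2}}\lesssim_JS^{-9/10}\|U\|_{L^\infty}^{1/5}$. Duhamel's formula and H\"older's inequality now bound the second norm by $C_JS^{-9/10}t_1^{4/5}$. The claim follows by continuity.

By axisymmetry, the bicharacteristic of $p$ that starts at $(0,e_1)$ has the form $x(t)=(c_et+y(t))e_1$, $\xi(t)=k(t)e_1$, where
\[
y'=\mathfrak c-c_e,\qquad k'=-k\,\partial_1\mathfrak c.
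\]
By \eqref{axis} and \eqref{appr}, $y'+\mathsf a\mathsf p(y)$ tends to $0$ in $L^1$ as $S\to\infty$. Gronwall's inequality gives $y\to0$ uniformly. Hence, for large $S$,
\begin{equation}\label{grow}
\log k(t_1)=\mathsf p'(0)\int_0^{t_1}\mathsf a\,dt+o(1)\geq c\delta\sqrt J.
\end{equation}
We fix such an $S$, large enough that $\|U\|_{L^\infty H^N}$ is small.

{\bf Step 3: a Gaussian beam.} Consider the linearization of \eqref{ql} at $U$. We follow the standard construction \cite{Ra}. Let $X=x-x(t)$ and $\varphi=\xi(t)\cdot X+\frac12X\cdot\mathsf H(t)X$. Here $\mathsf H(0)=iI$, and $\mathsf H$ solves the Riccati equation that makes $\partial_t\varphi+p(t,x,\nabla\varphi)=O(|X|^3)$. This solution exists on $[0,t_1]$, and $\operatorname{Im}\mathsf H>0$. Let $\mathbf r(t,x,\xi)$ be an eigenvector of the principal symbol for $p$, analytic in $\xi$. Near the ray put
\[
W_L:=L^{3/4}e^{iL\varphi}\big(b_0(t)\,\mathbf r(t,x,\nabla\varphi)+L^{-1}b_1(t)\big),
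\]
and cut it off away from the ray. The scalar $b_0$, with $b_0(0)=1$, solves the linear ODE that places the error of order $L^0$ on the ray in the range of the characteristic matrix. The vector $b_1$ then cancels this error. So $W_L$ solves the linearized system up to $O(L^{-1/2})$ in $L^\infty L^2$.

Let $(\dot n,\dot v)$ be the components of $\operatorname{Re}W_L$ that correspond to $(n_+,v_+)$. Up to $o(1)$ in $L^2$ as $L\to\infty$, the other components vanish and $\dot v=c_e(1+n_+)^{-1/2}\dot n\,e_1$. Let $\mathsf E:=\int c_e^2\dot n^2+(1+n_+)|\dot v|^2\,dx$. The linearized equations give
\begin{align*}
\mathsf E'&=-\int c_e^2\dot n^2\dv v_++2(1+n_+)\,\dot v\cdot(\dot v\cdot\nabla v_+)\,dx+o(1)\\
&=-\big(\tfrac12\dv v_++e_1\cdot\partial_1v_+\big)(t,x(t))\,\mathsf E+o(1).
\end{align*}
Along the ray, the continuity equation gives
\[
\frac d{dt}\log\sqrt{1+n_+}=-\frac12\dv v_++c_e\partial_1\sqrt{1+n_+}.
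\]
So $\mathsf E/(k\sqrt{1+n_+})$ is constant up to $o(1)$; this is the conservation of wave action. In particular $\|\operatorname{Re}W_L(t_1)\|_{L^2}\gtrsim1$ for large $L$, with a constant independent of $J$ and $S$. The Fourier transform of $\operatorname{Re}W_L(t_1)$ concentrates within distance $o(L)$ of $\pm Lk(t_1)e_1$.

{\bf Step 4: conclusion.} Let $\Psi:=L^{3/4}e^{iLx_1-L|x|^2/2}$ and $\varrho:=\sqrt{1+n_+(0,0)}$. Let $W_L^0$ be the real part of the vector with components
\[
\dot n=-\varrho L^{-2}\Delta\Psi,\qquad\dot v=c_e(iL)^{-1}\nabla\Psi,\qquad\dot E=\pm\varrho L^{-2}\nabla\Psi,
\]
and all other components zero. We choose the sign so that \eqref{con} holds. With the matching normalization of $\mathbf r$, we have $W_L^0-\operatorname{Re}W_L(0)\to0$ in $L^2$. Also $\|\la x\ra^{1/2}W_L^0\|_{H^N}\lesssim L^N$.

Let $U_L$ be the solution with data $U(0)+\delta L^{-N}W_L^0$. These data have weighted norm $O(\delta)$ and converge to $U(0)$ in $H^{N-1}$. So for large $L$ the solution $U_L$ exists on $[0,t_1]$, and it is bounded in $H^N$ by \eqref{std}. The $L^2$ estimate for differences gives $\|U_L-U\|_{L^2}=O(L^{-N})$, and then $\|U_L-U\|_{L^\infty}=o(1/L)$ by interpolation.

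Thus $\delta^{-1}L^N(U_L-U)$ solves a linear symmetrizable system whose coefficients are bounded in $C^1$ and within $o(1/L)$ of those of the linearized system. Since $\|W_L\|_{H^1}=O(L)$, the $L^2$ estimate gives $\delta^{-1}L^N(U_L-U)-\operatorname{Re}W_L\to0$ in $L^\infty L^2$. Restricting to the frequencies $|\xi|\geq Lk(t_1)/2$ and using \eqref{grow}, we obtain
\[
\liminf_{L\to\infty}\|U_L(t_1)-U(t_1)\|_{H^N}\gtrsim\delta\,k(t_1)^N\geq\delta e^{c\delta\sqrt J}.
\]
Since $J$ is arbitrary, the theorem follows. \qed

\appendix

\section{The dispersion relations and the linear estimates}\label{appA}

The first lemma extends part of the analysis in \cite[Appendix A]{GIP} to the range \eqref{par}. Let $c_s:=\sqrt{(1+T)/(1+\ve)}$, so that $c_i<c_s<c_e$.

\begin{lemma}\label{disp}
(i) The functions $\lambda_e,\lambda_b$ extend to even, and $\lambda_i$ to an odd, real analytic semialgebraic function on $\R$. At infinity there are convergent expansions $\lambda_\alpha=c_\alpha r+d_\alpha/r+\cdots$ with $d_\alpha>0$.

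(ii) $\lambda_\alpha-r\lambda_\alpha'>0$ for $r>0$, and $\lambda_i'(0)=c_s$. Consequently $\lambda_\alpha>c_\alpha r$, $\lambda_i<c_sr$, and $\lambda_i$ is strictly subadditive.

(iii) $\lambda_e(0)=\lambda_b(0)>0$, $\ \lambda_e''(0)<\lambda_b''(0)$, and $\lambda_e''\approx\lambda_b''\approx\la r\ra^{-3}$.

(iv) There is $r_*>0$ such that $\lambda_i''(r)/(r-r_*)\approx r\la r\ra^{-5}$ for $r>0$. With $c_*:=\lambda_i'(r_*)$, we have $0<c_*<c_i$ and $c_*\leq\lambda_i'\leq c_s$.
\end{lemma}

\begin{proof}
The claims about $\lambda_b$ are clear. With $d=T-\ve\ne0$,
\[
2\ve\lambda_{e,i}^2=1+\ve+(T+\ve)r^2\pm\mathsf g,\qquad\mathsf g:=\sqrt{(1-\ve+dr^2)^2+4\ve}.
\]
This gives (i), $\lambda_i'(0)=c_s$, and $\lambda_e(0)=\lambda_b(0)$.

The numbers $(\lambda_{e,i}/r)^2$ are the eigenvalues of $\mathcal D+r^{-2}\mathbf q\mathbf q^{\mathsf T}$. An eigenvector orthogonal to $\mathbf q$ would be an eigenvector of $\mathcal D$, hence a coordinate vector, which is impossible. So $(\lambda_{e,i}/r)'<0$, and (ii) follows. Differentiating \eqref{M} gives $c_i^2r\leq\lambda\lambda'\leq c_e^2r$ for $\lambda\in\{\lambda_i,\lambda_e\}$. Hence $\lambda_i'>0$ and $\lambda_e''(0)<\lambda_b''(0)$.

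Finally, we have
\[
(\lambda^3\lambda'')'=\tfrac12\lambda^2(\lambda^2)''',\qquad\mathsf g'''=48\ve d^2r\,\mathsf g^{-5}\big[(1+\ve)^2-d^2r^4\big].
\]
So $\lambda_e^3\lambda_e''$ is positive at $0$, increases, and then decreases. The function $\lambda_i^3\lambda_i''$ behaves like $-r^4$ near $0$, decreases, and then increases with positive derivative. By (i), both functions have a positive limit at infinity. This proves the claims on the second derivatives. Since $\lambda_i'$ increases to $c_i$ on $(r_*,\infty)$, we get $c_*<c_i$.
\end{proof}

In particular $|\partial^\beta\nabla\Lambda_\mu|\leq C^{|\beta|+1}\beta!\,h^{|\beta|}$ near the support of each block. We say that $\chi$ is \emph{smooth at scale $\ell$} if $|\partial^\beta\chi|\leq C^{|\beta|+1}(\beta!)^2\ell^{-|\beta|}$ for all $\beta$. If $g$ is supported in $|x|\leq R$, then $\widehat g/\|g\|_{L^1}$ is smooth at scale $1/R$.

\begin{lemma}\label{nsp}
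Let $\chi$ be compactly supported and smooth at scale $\ell$. Let $\phi$ be real, with $|\nabla\phi|\geq K$ and $|\partial^\beta\nabla\phi|\leq KC^{|\beta|}(\beta!)^2\ell^{-|\beta|}$, $\beta\neq0$, on $\operatorname{supp}\chi$. Then
\[
\Big|\int e^{i\phi}\chi\Big|\lesssim|\operatorname{supp}\chi|\,\exp\big(-c(K\ell)^{1/3}\big).
\]
The last factor is smaller than any power of $1/S$ if $K\ell\gtrsim m^4$.
\end{lemma}

\begin{proof}
The vector field $K\nabla\phi/|\nabla\phi|^2$ is smooth at scale $\ell$ on $\operatorname{supp}\chi$. So $j$ integrations by parts gain a factor $(Cj^3/(K\ell))^j$. Now optimize in $j$.
\end{proof}

We also use the trace inequality of Agmon and H\"ormander \cite{AH}: if $g$ is supported in $|x|\leq R$, then
\begin{equation}\label{trace}
\int_{||\xi|-r|\leq\ell}|\widehat g|^2\,d\xi\lesssim R\ell\,\|g\|_{L^2}^2,\qquad r\geq0.
\end{equation}
Indeed, a line parallel to $e_j$ meets the part of the shell where $|\xi_j|\geq|\xi|/2$ in a set of length $O(\ell)$. One then uses the Cauchy--Schwarz inequality in $x_j$ and Plancherel's theorem in the other variables.

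In the rest of this appendix $H,h$ are the parameters of a block $a$, and $\Lambda=\Lambda_\mu$. The kernel of $e^{-it\Lambda(D)}a(D)$ is
\begin{equation}\label{Krad}
K_a(t,x)=\frac c{|x|}\int_0^\infty e^{\mp it\lambda(r)}\sin(r|x|)\,a(r)\,r\,dr.
\end{equation}
For central blocks the Hessian of $\Lambda$ is nondegenerate. For the other blocks $\lambda'\approx1$. We integrate by parts in $\xi$ if $|x|\ll|t|$, and apply van der Corput's lemma to \eqref{Krad} otherwise. This gives
\begin{equation}\label{Kb}
|K_a|\lesssim\begin{cases}H^{5/2}h^{-1/2}|t|^{-3/2}&\text{if $a$ is regular},\\ \min\big(|t|^{-4/3},\,|t|^{-5/4}\big||x|-c_*|t|\big|^{-1/4}\big)&\text{if $a$ is degenerate}.\end{cases}
\end{equation}
For the last bound, split the integral at $|r-r_*|=c\,\big||x/t|-c_*\big|^{1/2}$. Use the first derivative of the phase on the inner part and the second derivative on the outer part. In all cases
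\begin{equation}\label{K43}
|K_a(t,x)|\lesssim H^3h^{-1/2}\la t\ra^{-4/3}.
\end{equation}

For $\omega\in\mathbb S^2$ and $t\in[S/2,4S]$ we use the coordinates $(z,t,x')$, where
\begin{equation}\label{coord}
z:=S\,x\cdot\omega/t,\qquad x':=x-(x\cdot\omega)\omega.
\end{equation}
Note that $dxdt\approx dzdx'dt$.

\begin{lemma}\label{lin}
Assume $H\leq S^{1/100}$ and $h\leq S^{4/5}$. Let $g\in L^2$ be supported in $|x|\leq R$, with $R\geq h$, and let $\theta,\Gamma$ be as in \eqref{Gamma}. Let $f=e^{-it\Lambda(D)}a(D)g$ for $t\in[S/2,4S]$.

(i) We have $\|f\|_{L^\infty}\lesssim\theta\Gamma^{1/2}\|g\|_{L^2}$ and, uniformly in $\omega$,
\begin{align}
\|f\|_{L^2_tL^\infty_x}&\lessapprox\min(1,R/\sqrt S)\,\Gamma^{1/2}\|g\|_{L^2},\label{St}\\
\|f\|_{L^2_zL^\infty_{t,x'}}&\lessapprox(\theta\Gamma)^{1/2}\|g\|_{L^2}\qquad\text{if }R\leq S.\label{Max}
\end{align}

(ii) Suppose that $a$ is degenerate and $R\leq S$. Multiply $a$ by a cutoff at scale $\ell$ to a shell $||\xi|-r_0|\leq\ell$, where $\max(\theta,S^{-1/2})\leq\ell\leq1$. Then \eqref{St} and \eqref{Max} hold with $\Gamma$ replaced by $\ell$, and with $\|g\|_{L^2}$ replaced by
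\[
\min(1,R\ell)^{1/2}\,\|\widehat g\|_{L^2(||\xi|-r_0|\lesssim\ell+1/R)}.
\]
\end{lemma}

\begin{proof}
If $R\geq S$, the claims follow from Bernstein's inequality and from a $TT^*$ argument based on \eqref{K43}. Assume $R\leq S$. By \eqref{Kb}, for every ball $\mathsf B$ of radius $R$,
\begin{equation}\label{Kball}
\|K_a(t)\|_{L^2(\mathsf B)}^2\lesssim\theta^2\Gamma/h.
\end{equation}
This gives the $L^\infty$ bound. In case (ii), the integral in \eqref{Krad} is $O(\ell)$ pointwise and $O(\ell^{1/2})$ in $L^2(d|x|)$, and the kernel is negligible for $|x|\ll S$. So \eqref{Kball} holds with the right-hand side $\theta^2\ell\min(1,R\ell)$.

Let $\vartheta:=\max(\theta,h/R)\in[\sqrt{h/S},1]$. Take a partition of unity $\sum_p\chi((\cdot-p)/\vartheta)=1$, with $p\in\vartheta\mathbb Z^3$, and put
\[
\chi_p(\xi):=\chi\big((\nabla\Lambda(\xi)-p)/\vartheta\big),\qquad f_p:=\chi_p(D)f.
\]
Near the support of $a$, the function $\chi_p$ is smooth at scale $\vartheta/h$. Thus $a\chi_p$ is smooth at scale $1/(S\vartheta)$, also in case (ii). Since $R\leq S\vartheta$, Lemma \ref{nsp} shows that $f_p$ is negligible outside the tube
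\[
\mathcal T_p:=\{(t,x):|x/t-p|\leq m^4\vartheta\}.
\]
These tubes overlap $\lessapprox1$ times. So it suffices to estimate each $f_p$ on $\mathcal T_p$ and to sum the squares.

{\bf Case 1:} $R\leq\sqrt{Sh}$, so that $\vartheta=h/R$. Let $\widetilde a$ be a cutoff that equals $1$ on the support of $a$ and is smooth at scale $1/R$. In case (ii) we take it supported in $||\xi|-r_0|\lesssim\ell+1/R$. Then $g_p:=(\widetilde a\chi_p)(D)g$ is negligible for $|x|\geq m^4R$, and $f_p=K_a*g_p$. By \eqref{Kball},
\[
\|f_p\|_{L^\infty}^2\lessapprox\theta^2\Gamma h^{-1}\|g_p\|_{L^2}^2,
\]
with an additional factor $\min(1,R\ell)$ in case (ii). On $\mathcal T_p$ the variable $z$ ranges over an interval of length $\lessapprox S\vartheta=h/\theta$, which gives \eqref{Max}. Since $S\theta^2/h\leq\min(1,R^2/S)$, we also get \eqref{St}.

{\bf Case 2:} $R\geq\sqrt{Sh}$, so that $\vartheta=\theta$, and $R\ell\geq1$ in case (ii). Let $K_p(\tau,y)$ be the kernel of $e^{-i\tau\Lambda(D)}(a\chi_p)^2(D)$. We claim that
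\begin{equation}\label{Kp}
|K_p(\tau,y)|\lesssim\frac\Gamma{|\tau|+h/\theta^2}.
\end{equation}
For central blocks $a\chi_p$ is a bump function at scale $\theta$. So $|K_p|\lesssim\min(\theta^3,|\tau|^{-3/2})$, which suffices.

For the other blocks, the radii $r$ in the support of $a\chi_p$ satisfy $|\lambda'(r)-|p||\lesssim\theta$. By Lemma \ref{disp} they form a set $\mathsf I$ with
\[
\int_{\mathsf I}r\,dr\lesssim\Gamma,\qquad\int_{\mathsf I}r^2\,dr\lesssim\Gamma/h.
\]
For fixed $r$, the amplitude is a bump function on a spherical cap of angular radius $O(\theta)$. So the support has volume $\lesssim\Gamma\theta^2/h$, which proves \eqref{Kp} for $|\tau|\leq h/\theta^2$. If $|y|\ll|\tau|$, one integration by parts in $\xi$ gains a factor $h/(\theta|\tau|)$ over this volume. If $|y|\gtrsim|\tau|$, one integration by parts in the angle between $\xi$ and $y$ bounds the spherical integral by $C/(r|y|)$. In both cases $|K_p|\lesssim\Gamma/|\tau|$, and \eqref{Kp} follows.

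A $TT^*$ argument based on \eqref{Kp} gives \eqref{St}. For \eqref{Max}, Lemma \ref{nsp} shows that $K_p$ is negligible unless $|y-\tau p|\lessapprox\theta(|\tau|+h/\theta^2)$. Let $(t,x),(\bar t,\bar x)\in\mathcal T_p$, and put $\tau=t-\bar t$ and $y=x-\bar x$. Then
\[
t(x/t-\bar x/\bar t\,)=(y-\tau p)-\tau(\bar x/\bar t-p).
\]
So $|z-\bar z|\lessapprox\theta(|\tau|+h/\theta^2)$ wherever the kernel is not negligible, and \eqref{Kp} gives
\[
|K_p(t-\bar t,x-\bar x)|\lessapprox\frac{\theta\Gamma}{|z-\bar z|+h/\theta}.
\]
The right-hand side has integral $\lessapprox\theta\Gamma$ in $z$ over $\mathcal T_p$. Another $TT^*$ argument gives \eqref{Max}.
\end{proof}

\begin{lemma}\label{LS}
Suppose that $g$ is supported in $|x\cdot\omega|\gtrsim R$, where $m^2\sqrt{Sh}\leq R\lesssim S$, and that $H\leq S$. Then, on $[S/2,4S]$,
\[
\|e^{-it\Lambda(D)}a(D)g\|_{L^\infty_zL^2_{t,x'}}\lesssim(S/R)^{1/2}\|g\|_{L^2}.
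\]
\end{lemma}

\begin{proof}
Take $\omega=e_1$, fix $z$, and let $\phi(\xi):=\Lambda(\xi)-z\xi_1/S$. On the hyperplane $x_1=zt/S$ the wave equals $c\int e^{ix'\cdot\xi'-it\phi(\xi)}a\widehat g\,d\xi$. By Plancherel's theorem in $x'$ we may fix $\xi'$. Split the integral in $\xi_1$ with the cutoff $\psi(CS\partial_1\phi/R)$, where $C$ is large.

In one part $|\partial_1\phi|\gtrsim R/S$. Since $\phi$ is semialgebraic, it has a uniformly bounded number of intervals of monotonicity in $\xi_1$. On each of them we take $\phi$ as the variable, and Plancherel's theorem in $t$ gives the stated bound.

In the other part the amplitude is smooth at scale $R/(Sh)$. For $y$ in the support of $g$ we have $|y_1+t\partial_1\phi|\gtrsim|y_1|\gtrsim R$. Since $R^2/(Sh)\geq m^4$, this part is negligible by Lemma \ref{nsp}.
\end{proof}

\section{Description of the resonances}\label{appB}

Recall the functions $\Phi$ and $\Xi$ from \eqref{phase}, and that $\xi=\xi_1+\xi_2$.

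\begin{lemma}\label{res}
(i) There is $C_0$ such that $|\Phi|+|\Xi|\gtrsim1/|\xi_1|$ whenever $|\xi_1|\geq C_0\la\xi_2\ra^3$. The same holds with the indices exchanged.

(ii) Let $\alpha_1=\alpha_2=i$ and let $\eta$ be small. If $||\xi_1|-r_*|\leq\eta$ and $|\Xi|\leq\eta$, then $|\Phi|\gtrsim\lambda_\alpha(|\xi|)$.

(iii) There are a finite set $\mathcal R\subset[0,\infty)$ and $M\geq1$ with the following property. Let $0<\kappa\leq1$ and $|\xi_1|,|\xi_2|\leq1/\kappa$. Assume that those of $\xi,\xi_1,\xi_2$ that belong to the ion branch have length at least $\kappa$, and that $\operatorname{dist}(|\xi_j|,\mathcal R)\geq\kappa$ for $j=1$ or $j=2$. Then $|\Phi|+|\Xi|\gtrsim\kappa^M$.
\end{lemma}

\begin{proof}
(i) If $\mu\neq\mu_1$, then $|\Phi|\gtrsim|\xi_1|$, because the six numbers $\pm c_\alpha$ are distinct. If $\alpha_2=i$ and $|\xi_2|$ is small, then $|\Xi|\gtrsim1$, because $c_s\notin\{c_i,c_e,c_b\}$. In the remaining case Taylor's formula gives
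\[
\Phi=\xi_2\cdot\Xi-\iota_2(\lambda_{\alpha_2}-r\lambda_{\alpha_2}')(|\xi_2|)+O(|\xi_2|^2/|\xi_1|).
\]
By Lemma \ref{disp}(i)--(ii), the middle term has size $\gtrsim\la\xi_2\ra^{-1}$. So $|\Phi|+|\Xi|\gtrsim\la\xi_2\ra^{-2}$ if $C_0$ is large.

(ii) The minimum of $\lambda_i'$ on $[0,\infty]$ is attained only at $r_*$. Hence $\xi_2-\iota_1\iota_2\xi_1\to0$ as $\eta\to0$. If $\iota_1=\iota_2$, the claim follows from
\[
\lambda_i(2r_*)<2\lambda_i(r_*)<2c_sr_*<\lambda_e(2r_*)<\lambda_b(2r_*).
\]
If $\iota_1=-\iota_2$, then $|\lambda_i(|\xi_1|)-\lambda_i(|\xi_2|)|\leq c_0|\xi|\leq(c_0/c_i)\lambda_\alpha(|\xi|)$, and the claim follows since $c_0<c_i$.

(iii) We first show that $|\xi_1|$ and $|\xi_2|$ take finitely many values on the set where $\Phi=0$, $\Xi=0$, and all ion frequencies are nonzero. Let $\iota=\iota_1\iota_2$ and $r_j=|\xi_j|$. The equation $\Xi=0$ forces $|\xi|=|r_1+\iota r_2|$, and then $\Phi=0$ gives
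\begin{equation}\label{rr}
\lambda_\alpha(r_1+\iota r_2)^2-\big(\lambda_{\alpha_1}(r_1)+\iota\lambda_{\alpha_2}(r_2)\big)^2=0.
\end{equation}
Suppose that $\alpha_1=\alpha_2=i$. Then \eqref{rr} is excluded by strict subadditivity if $\alpha=i$, and by $|\lambda_i(r_1)+\iota\lambda_i(r_2)|\leq c_s|\xi|$ if $\alpha\neq i$.

Otherwise we may assume $c_{\alpha_1}\leq c_{\alpha_2}$, so that $\alpha_2\neq i$. Then $r_2=\tau(r_1)$, where $\tau:=(\lambda_{\alpha_2}')^{-1}\circ\lambda_{\alpha_1}'$ is analytic and semialgebraic on $[0,\infty)$. The left-hand side of \eqref{rr} becomes an analytic semialgebraic function $P(r_1)$. It has finitely many zeros unless it vanishes identically. There are four cases.
\begin{itemize}
\item If $\alpha_1=\alpha=i$, then $P(0)<0$.
\item If $\alpha_1=i\neq\alpha$, then $\tau$ is bounded and $P(r)/r^2\to c_\alpha^2-c_i^2>0$ as $r\to\infty$.
\item If $\alpha_1\neq i$ and $(\alpha,\iota)\neq(i,-1)$, then $P(0)=\lambda_\alpha(0)^2-(1+\iota)^2\lambda_b(0)^2\neq0$.
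\item If $\alpha_1\neq i$ and $(\alpha,\iota)=(i,-1)$, then $\alpha_1=\alpha_2$ would force $\xi=0$, which is excluded. So $(\alpha_1,\alpha_2)=(e,b)$ and $\tau'(0)<1$. Then $P(r)=c_s^2(1-\tau'(0))^2r^2+O(r^4)$ near $0$.
\end{itemize}
This proves finiteness. Let $\mathcal R$ be the set of these values, for all choices of $\mu,\mu_1,\mu_2$.

The conditions in (iii) define a semialgebraic family of compact sets, decreasing in $\kappa$. On each of them $|\Phi|+|\Xi|$ is continuous and positive. Its minimum is therefore a positive nondecreasing semialgebraic function of $\kappa$. By the Tarski--Seidenberg theorem, such a function is $\gtrsim\kappa^M$ for some $M$ \cite[Appendix A.2]{Ho}.
\end{proof}

\end{document}
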